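\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\Var}{Var}

\title{Sub-quadratic Spanners for Every Family of Metrics:\\ Sharp Stretch Thresholds, with Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for every family of finite metric spaces, the stretch at which spanners of sub-quadratic size become possible. There is a sharp threshold in each of three models: ordinary spanners, undirected spanners with non-metric Steiner nodes, and directed ones. Below the threshold $\Omega(n^2/\log n)$ edges are necessary, and above it $n^{2-\Omega(1)}$ edges suffice. Each threshold is an explicit geometric parameter of the family.

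For $\ell_p$ in unbounded dimension, $1\le p<\infty$, the three thresholds are $1+\kappa_p$, $\kappa_p$ and $1$, where $\kappa_p=\max\{1,2^{1-2/p}\}$. For every fixed $p$ we obtain directed $(1+\eps)$-spanners of size $n^{2-\Omega(\eps/\log(1/\eps))}$. As an application, we compute a $(1+\eps)$-approximation to the Earth-Mover Distance in $\ell_p$, $p>2$, in truly sub-quadratic time.
\end{abstract}

\section{Introduction}

A $t$-spanner of a finite metric space $(X,d)$ is a weighted graph whose shortest-path distance between any $x,y\in X$ lies between $d(x,y)$ and $t\cdot d(x,y)$. The factor $t$ is the stretch, and the number of edges is the size \cite{PS89}. For general metrics, the size drops abruptly at stretch $3$. Every $n$-point metric has a $3$-spanner of size $O(n^{3/2})$ \cite{ADDJS93}, whereas at any smaller stretch there are metrics that take $\Omega(n^2)$ bits to describe \cite{TZ05}. For points in a normed space of fixed dimension there is no such barrier, as linear size is possible at every stretch $1+\eps$ \cite{NS07}.

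High-dimensional spaces lie between these two cases. Har-Peled, Indyk and Sidiropoulos \cite{HIS13} built Euclidean $t$-spanners of size $n^{1+O(1/t^2)}$, a bound that is useful only for large $t$. Andoni and Zhang \cite{AZ23} asked what happens at small stretch, and found that the answer depends on the model. Nearly $n^2$ edges are needed below stretch $2$, and below stretch $\sqrt2$ if extra points of $\R^d$ may be added. With abstract extra nodes, they obtained stretch $1+\eps$ with $n^{2-\Omega(\eps^3)}$ undirected edges or $n^{2-\Omega(\eps^2)}$ directed edges. From this they derived a sub-quadratic algorithm for the Earth-Mover Distance (EMD).

The directed bound has since been improved to $n^{2-\Omega(\eps)}$ for $\ell_p$ with $p\in[1,2]$, and matched by a Euclidean lower bound of $n^{2-O(\eps)}$ \cite{JPSWZ26}; see the accounts in \cite{KP26a,APSZ26}. For the same range of $p$, EMD can now be approximated in time $n^{2-\tilde\Omega(\eps^{1/3})}$ \cite{BCJW25}.

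These results rest on tools that are specific to $p\le2$, such as locality-sensitive hashing. For $p>2$, the recent sub-quadratic algorithms for spanners and EMD in \cite{APSZ26} have approximation $O(\log p)$. Even for ordinary spanners in $\ell_1$, it is noted in \cite{KP26a} that nothing better than the bound for general metrics is known at any fixed stretch above $2$. More basically, it has not been clear which property of a space makes sub-quadratic spanners possible.

\subsection{Our contributions}

We answer the following question, whose Euclidean case is the starting point of \cite{AZ23}.

\begin{question}\label{q:main}
Given a family of metric spaces, at what stretch does it admit spanners of sub-quadratic size?
\end{question}

Throughout, $\cM$ is a family of finite metric spaces closed under taking subspaces. When we call $\ell_p$ a family, we mean all finite subsets of $\ell_p^d$ for all $d$. An \emph{ordinary} spanner of $X$ is an undirected graph with vertex set $X$. A \emph{Steiner} spanner may have extra nodes, which need not be points of any space, and it may be \emph{undirected} or \emph{directed}. Edge lengths are non-negative, and in every model we require $d(x,y)\le d_H(x,y)\le t\cdot d(x,y)$ for all ordered pairs $x,y\in X$.

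We say that $t^*$ is the \emph{threshold} of $\cM$ in a given model if both of the following hold.
\begin{itemize}
\item For every $t>t^*$ there is $\delta>0$ such that every $n$-point space in $\cM$ has a $t$-spanner of size $O(n^{2-\delta})$.
\item For every $1\le t<t^*$ and all large $n$, some space in $\cM$ with at most $n$ points needs size $\Omega(n^2/\log n)$.
\end{itemize}
The constants may depend on $\cM$ and $t$, but not on the aspect ratio. The definition excludes intermediate behavior, such as size $n^2/2^{\sqrt{\log n}}$ over an interval of stretches, so even the existence of a threshold needs proof.

\paragraph{Thresholds for every family.} The answer involves three parameters.

\begin{definition}\label{def:params}
Points $a_1,\dots,a_k$ of a space $X$ are \emph{$c$-shattered} if there are $r>0$ and points $b_S\in X$, one for each $S\subseteq[k]$, such that
\[
d(a_i,b_S)\le r\ \text{ for } i\in S,\qquad d(a_i,b_S)>cr\ \text{ for } i\notin S .
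\]
Let $\lambda(\cM)$ be the supremum of all $c\ge1$ such that spaces in $\cM$ contain arbitrarily large $c$-shattered sets. If there is no such $c$, let $\lambda(\cM)=1$.

For $k\ge2$, a \emph{$k$-biclique} is a pair of disjoint $k$-point subsets $A,B$ of a space in $\cM$. Let $r(A,B)=\max_{a\in A,b\in B}d(a,b)$, and let $\sep(A)$ be the least distance between distinct points of $A$. With suprema over all $k$-bicliques (and $\sup\emptyset=0$), put
\[
\kappa^{(k)}=\sup\frac{\min\{\sep(A),\sep(B)\}}{r(A,B)},\qquad
\sigma^{(k)}=\sup\frac{\sep(A)+\sep(B)}{2\,r(A,B)} .
\]
Both sequences are non-increasing. Their limits are $\kappa(\cM)$ and $\sigma(\cM)$.
\end{definition}

\begin{theorem}[See Sections~\ref{sec:lower}--\ref{sec:undirected}]\label{thm:main}
Every family $\cM$ has a threshold in each of the three models. It equals
\begin{enumerate}
\item $\lambda(\cM)$ for directed Steiner spanners;
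\item $\max\{\lambda(\cM),\sigma(\cM)\}$ for undirected Steiner spanners;
\item $1+\kappa(\cM)$ for ordinary spanners.
\end{enumerate}
\end{theorem}

For the family of all metrics, $\lambda=3$ and $\kappa=\sigma=2$, so all three thresholds are $3$. In fixed dimension $\kappa=0$, so they are all $1$.

Below stretch $\lambda(\cM)$, every encoding of the distances needs $\Omega(n^2)$ bits (Lemma~\ref{lem:lbdir}). So Theorem~\ref{thm:main} turns any nontrivial compression into a spanner. If $n$ points from $\cM$ can be encoded in $o(n^2)$ bits with distortion $t$, by whatever method, then they have directed Steiner spanners of size $n^{2-\Omega(1)}$ at every stretch above $t$.

\paragraph{Thresholds for $\ell_p$.} We compute all three parameters for every $\ell_p$.

\begin{theorem}[See Section~\ref{sec:lpthr}]\label{thm:lp}
Let $1\le p<\infty$ and $\kappa_p=\max\{1,2^{1-2/p}\}$. The threshold of $\ell_p$ is $1$ for directed Steiner spanners, $\kappa_p$ for undirected Steiner spanners, and $1+\kappa_p$ for ordinary spanners.
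\end{theorem}

In particular, subsets of $\ell_1$ and $\ell_2$ have ordinary spanners of truly sub-quadratic size at every stretch above $2$. The directed $(1+\eps)$-spanners of \cite{AZ23} have an analogue for every $p<\infty$, while the undirected ones have an analogue exactly when $p\le2$. We also show that the constant $\sqrt2$ in the lower bound of \cite{AZ23} is optimal (Proposition~\ref{prop:sqrt2}), and that the Schatten $p$-norms have directed threshold above $1$ for every $p\ne2$ (Proposition~\ref{prop:schatten}).

For directed spanners in $\ell_p$ we get a much better exponent than the general theorem provides.

\begin{theorem}[See Section~\ref{sec:lpdir}]\label{thm:lpdir}
Fix $1\le p<\infty$ and $\eps\in(0,1)$. Every $n$-point subset of $\ell_p$ has a directed Steiner $(1+\eps)$-spanner of size $O(n^{2-\delta})$, where $\delta=\Omega\big(\eps\,4^{-p}/(p+\log(1/\eps))\big)$.
\end{theorem}

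Finite Euclidean sets embed into $\ell_p$ with distortion arbitrarily close to $1$. By the lower bound of \cite{JPSWZ26}, the dependence of $\delta$ on $\eps$ is therefore optimal up to the logarithm.

\paragraph{Sub-quadratic Earth-Mover Distance for $p>2$.} Given $n$-point sets $P,Q\subset\ell_p^d$, the EMD problem asks for a perfect matching between them of least total length. Let $\Delta$ be the ratio of the largest to the smallest nonzero distance in $P\cup Q$. Running times count real arithmetic at unit cost.

\begin{theorem}[See Section~\ref{sec:emd}]\label{thm:emd}
Fix $2<p<\infty$ and $\eps\in(0,1)$. There is a randomized algorithm that, with high probability, finds a $(1+\eps)$-approximate EMD matching in $\ell_p^d$ in time $n^{2-\delta}\poly(d,\log\Delta)$, where $\delta=\Omega_p(\eps^{O(p)})$.
\end{theorem}

We do not determine the best exponent above the threshold in general. In particular, our results do not decide whether the Euclidean bound $n^{1+O(1/t^2)}$ is optimal for large $t$. Theorems~\ref{thm:main}--\ref{thm:lpdir} are existence statements, and only Theorem~\ref{thm:emd} makes a claim about time.

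\subsection{Our techniques}

It suffices to treat one distance scale $r$ at a time (Section~\ref{sec:scales}). Call a pair \emph{near} if its distance is at most $r$, and \emph{far} if its distance exceeds $tr$. A directed Steiner node can connect all pairs of a rectangle $A\times B$ with $|A|+|B|$ edges, provided that the rectangle has no far pair. The task is to cover the near pairs cheaply with such rectangles.

A natural approach, close to that of \cite{AZ23}, is to cut the points into groups of size $m$ and show that an outside point can interact with a group in only $\poly(m)$ ways. If every pair were near or far, this would follow from the absence of large shattered sets by the Sauer--Shelah lemma. But some pairs are neither, and for such partial relations the conclusion is false: superpolynomially many patterns can be necessary even when no two points are shattered \cite{AHHM21}.

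\paragraph{Lower bounds.} Shattered sets give the usual counting bound. The other two obstructions are bicliques whose sides are well separated. In an ordinary spanner, a detour has to pay for a step inside one side. In an undirected Steiner spanner, two paths that meet would create a shortcut inside one side. The upper bounds show that there are no further obstructions.

\paragraph{Upper bound: directed spanners.} We avoid classifying the points at all. It is enough to find, in every dense set of near pairs, one rectangle in which these pairs greatly outnumber the far ones. If there is none, we build a shattered set. Dependent random choice \cite{FS11} gives a set in which almost all $k$-tuples have many common near neighbors. We then pick the points $b_S$ one by one while keeping a large set of candidates for each $a_i$, as in \cite{EHP00}. These two tools have been combined before in Tur\'an problems with a forbidden induced subgraph \cite{HMST25}. The point here is that the argument never has to look at pairs that are neither near nor far.

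\paragraph{Upper bound: undirected and ordinary spanners.} We use the asymmetric star of \cite{AZ23}, which applies when the diameters of $A$ and $B$ sum to at most $2tr$. There the low-diameter pieces come from hashing. We obtain them in any metric by removing groups of a fixed size in order of increasing diameter. Points that are removed late contain many well-separated tuples, by Ramsey's theorem. The counting argument of \cite{KST54} then shows that few near pairs join groups whose diameters are too large.

\paragraph{Upper bound: $\ell_p$.} A dense set of near pairs has a dense subset inside a ball of radius $2r$. Within such a ball we only need $\|x-y\|_p^p$ up to an additive error, and a sketch of constant size achieves this. The sketch rescales coordinates at random, as in precision sampling \cite{AKO11}. Restricting to a ball around a data point is also the starting point of the near neighbor structure of \cite{BG19}.

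\section{Lower Bounds in the Three Models}\label{sec:lower}

The three lemmas of this section give the lower bounds in Theorem~\ref{thm:main}. The first one also covers undirected spanners, since an undirected edge can be replaced by two directed ones. Let $m=\lfloor n/2\rfloor\ge2$.

\begin{lemma}\label{lem:lbdir}
Let $1\le t<\lambda(\cM)$. Any scheme that encodes lists of $n$ points from spaces in $\cM$, so that all distances can be recovered within a factor $t$, uses $\Omega(n^2)$ bits on some list. Some space in $\cM$ with at most $n$ points needs $\Omega(n^2/\log n)$ edges in every directed Steiner $t$-spanner.
\end{lemma}

\begin{proof}
Choose $c>t$ and $c$-shattered points $a_1,\dots,a_m$, with witnesses $r$ and $(b_S)$. For each of the $2^{m^2}$ sequences $S_1,\dots,S_m\subseteq[m]$, consider the list $a_1,\dots,a_m,b_{S_1},\dots,b_{S_m}$. An estimate of $d(a_i,b_{S_j})$ is at most $tr$ if $i\in S_j$, and exceeds $cr$ otherwise. So the estimates determine the sequence, which proves the first claim.

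Suppose each of these subspaces has a spanner with at most $e$ edges, where $e\ge n$. Delete the edges longer than $tr$ and the isolated Steiner nodes. Round each remaining length up to a multiple of $(c-t)r/e$. A simple path grows by at most $(c-t)r$, so the distance from $a_i$ to $b_{S_j}$ is now at most $cr$ exactly when $i\in S_j$. The rounded graph, with the positions of the listed points, has a description of $O(e\log e)$ bits. Hence $e\log e=\Omega(n^2)$.
\end{proof}

The next proof is a simple case of the path-intersection argument in \cite[Lemma 2.1]{AZ23}.

\begin{lemma}\label{lem:lbund}
Let $1\le t<\sigma(\cM)$. Some $2m$-point space in $\cM$ needs $m^2$ edges in every undirected Steiner $t$-spanner.
\end{lemma}

\begin{proof}
Take an $m$-biclique with $\sep(A)+\sep(B)>2tr$, where $r=r(A,B)$. In a spanner of $A\cup B$, fix a shortest path for each $(a,b)\in A\times B$. For a node $v$, let $U(v)\subseteq A\times B$ be the set of pairs whose path contains $v$.

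Suppose $(a,b),(a',b')\in U(v)$. Exchanging halves of the two paths at $v$ gives $d(a,a')+d(b,b')\le 2tr$, so $a=a'$ or $b=b'$. Thus every $U(v)$ lies in a single row or a single column of $A\times B$.

Now follow the path of $(a,b)$. At its start, $U(a)$ is the whole row of $a$, and at its end, $U(b)$ is the whole column of $b$. So the path has an edge $uv$ such that $U(u)$ lies in the row of $a$ and $U(v)$ does not. Since $(a,b)\in U(v)$, the set $U(v)$ lies in the column of $b$. No other pair uses the edge $uv$.
\end{proof}

\begin{lemma}\label{lem:lbord}
Let $1\le t<1+\kappa(\cM)$. Some $2m$-point space in $\cM$ needs $m^2$ edges in every ordinary $t$-spanner.
\end{lemma}

\begin{proof}
Choose $0<c<\kappa(\cM)$ and $\eta>0$ with $t<1+c-3\eta$. There are arbitrarily large bicliques in which both sides have separation at least $cr$ and all cross distances are at most $r$. By the bipartite Ramsey theorem, we can pass to an $m$-biclique $A,B$ whose cross distances also lie in one interval $[\rho,\rho+\eta r]$. The triangle inequality gives $2(\rho+\eta r)\ge cr$.

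Consider a simple path in $A\cup B$ from $a\in A$ to $b\in B$ with at least two edges. It has a cross edge, and it also has an edge inside a side or two more cross edges. Its length is therefore at least
\[
\rho+\min\{cr,2\rho\}\ \ge\ \rho+(c-2\eta)r\ \ge\ d(a,b)+(c-3\eta)r\ >\ t\cdot d(a,b).
\]
So the spanner contains every edge $ab$.
\end{proof}

\section{Directed Steiner Spanners}\label{sec:directed}

We prove the upper bound in the first part of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:dir}
For every $t>\lambda(\cM)$ there is $\delta>0$ such that every $n$-point space in $\cM$ has a directed Steiner $t$-spanner of size $O(n^{2-\delta})$.
\end{theorem}

In any model, an \emph{$(r,t)$-spanner} of $X$ is a graph that shortens no distance of $X$ and joins each pair at distance at most $r$ by a path of length at most $tr$. By the triangle inequality, a union of graphs that share only points of $X$ shortens no distance if none of them does. Lemma~\ref{lem:scales} assembles $(r,t_0)$-spanners into a $t$-spanner for any $t>t_0$, at a constant-factor cost in size.

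The one-scale problem is purely combinatorial. Let $U,V$ be sets with at most $n$ elements each, and let $N,F\subseteq U\times V$ be disjoint sets of \emph{near} and \emph{far} pairs. A rectangle $A\times B$ has \emph{weight} $|A|+|B|$, and it is \emph{clean} if it is disjoint from $F$. A \emph{clean cover} is a collection of clean rectangles whose union contains $N$. We call $a_1,\dots,a_k\in U$ \emph{shattered} if for each $S\subseteq[k]$ there is $b_S\in V$ with $(a_i,b_S)\in N$ for $i\in S$ and $(a_i,b_S)\in F$ for $i\notin S$.

\begin{lemma}\label{lem:cover}
For every $k\ge1$ there is $\delta=2^{-O(k)}$ such that, if no $k$ elements of $U$ are shattered, then there is a clean cover of total weight $O_k(n^{2-\delta})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:dir}]
Fix $\lambda(\cM)<t_0<t$, and fix $k$ such that no space in $\cM$ has $k$ points that are $t_0$-shattered. Given $X$ and $r$, apply Lemma~\ref{lem:cover} with $U=V=X$, where pairs at distance at most $r$ are near and pairs at distance above $t_0r$ are far. For each rectangle $A\times B$ of the cover, create a node with incoming edges of length $t_0r$ from $A$ and outgoing edges of length $0$ to $B$. This is an $(r,t_0)$-spanner, and Lemma~\ref{lem:scales} completes the proof.
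\end{proof}

\subsection{From one rectangle to a cover}

For $E\subseteq N$ and $\mu>0$, call a nonempty rectangle $R=A\times B$ \emph{$\mu$-good for $E$} if
\[
\mu\,|E\cap R|\ \ge\ |F\cap R|+|A|+|B| .
\]

\begin{lemma}\label{lem:greedy}
Suppose that every $E\subseteq N$ with $|E|\ge\mu n^2$ has a $\mu$-good rectangle. Then there is a clean cover of total weight $O(\mu n^2\log n)$.
\end{lemma}

\begin{proof}
We first extract a clean rectangle from a good rectangle $A\times B$. For $b\in B$, let $e_b$ be its number of $E$-neighbors in $A$, and let $f_b$ be one plus its number of $F$-neighbors in $A$. Then $\mu\sum_b e_b\ge\sum_b f_b+|A|$. Split $B$ into $\ell=O(\log n)$ classes $B_j=\{b:2^j\le f_b<2^{j+1}\}$. For some $j$,
\[
\mu\ell\sum_{b\in B_j}e_b\ \ge\ 2^j|B_j|+|A| .
\]
Let $A'$ contain each element of $A$ independently with probability $q=2^{-j-2}$. Let $B'$ be the set of elements of $B_j$ with no $F$-neighbor in $A'$. The rectangle $R'=A'\times B'$ is clean. Since $E$ and $F$ are disjoint, a pair of $E\cap(A\times B_j)$ lies in $R'$ with probability at least $q(1-q2^{j+1})=q/2$. Therefore
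\[
8\mu\ell\cdot\E|E\cap R'|\ \ge\ |B_j|+4q|A|\ >\ \E\big[|A'|+|B'|\big].
\]
So some clean rectangle $R'$ has weight less than $8\mu\ell\,|E\cap R'|$.

Apply this repeatedly to the set $E$ of near pairs not yet covered, as long as $|E|\ge\mu n^2$. The rectangles chosen have total weight at most $8\mu\ell n^2$. Cover each remaining pair by its own rectangle, at total weight at most $2\mu n^2$.
\end{proof}

\subsection{Finding a good rectangle: Proof of Lemma~\ref{lem:cover}}

Set
\[
h=k(k+3)2^k+1,\qquad \mu=n^{-1/(3h)},\qquad \alpha=\mu^{k+1},\qquad\beta=\mu^{k+3}.
\]
We may assume that $n$ is large enough that $\mu\le1/16$. After adding elements that belong to no pair, we may also assume that $|U|=|V|=n$. By Lemma~\ref{lem:greedy}, it suffices to show that every $E\subseteq N$ with $|E|\ge\mu n^2$ has a $\mu$-good rectangle; then $\delta=1/(4h)$ works. Suppose that some such $E$ has none. We will find $k$ shattered elements.

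\textbf{Step 1: near neighbors come with far neighbors.}
Let $W\subseteq U$ with $|W|\ge1/\beta$. Call $b\in V$ \emph{pure for $W$} if it has at least $\alpha|W|/4$ $E$-neighbors in $W$ and fewer than $\beta|W|$ $F$-neighbors in $W$. We claim that the set $B$ of pure elements has $|B|<1/\beta$. Otherwise $R=W\times B$ would be good, because
\[
|F\cap R|+|W|+|B|\ \le\ 3\beta|W||B|\ \le\ \tfrac14\mu\alpha|W||B|\ \le\ \mu|E\cap R| .
\]

\textbf{Step 2: dependent random choice.}
Pick $h$ elements of $V$ uniformly and independently, and let $U^*\subseteq U$ be the set of their common $E$-neighbors. By convexity, $\E|U^*|=\sum_{a}(\deg_E(a)/n)^h\ge\mu^hn$, and hence $\E|U^*|^k\ge\mu^{hk}n^k$.

Call a tuple in $U^k$ \emph{poor} if its entries have fewer than $\alpha n$ common $E$-neighbors. Let $Y$ be the number of poor tuples in $(U^*)^k$. Then $\E Y\le\alpha^hn^k=\mu^h\cdot\mu^{hk}n^k$. So there is an outcome with $2|U^*|^k\ge\mu^{hk}n^k+\mu^{-h}Y$. For this outcome,
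\[
|U^*|\ \ge\ \tfrac12\mu^hn=\tfrac12\mu^{-2h},\qquad Y\ \le\ 2\mu^h|U^*|^k .
\]

\textbf{Step 3: shattering.}
Start with $W_1=\dots=W_k=U^*$, and process the $2^k$ sets $S\subseteq[k]$ in any order. Each step will replace every $W_i$ by a subset of at least $\beta$ times its size. So at all times
\[
|W_i|\ge\beta^{2^k}|U^*|\ge\mu^{h-1}\cdot\tfrac12\mu^{-2h}\ge 1/\beta,
\qquad
\prod_i|W_i|\ge\mu^{h-1}|U^*|^k\ge2Y .
\]
At most half of the tuples in $W_1\times\dots\times W_k$ are poor. Let $q_i(b)$ be the fraction of $W_i$ that is $E$-adjacent to $b$. Averaging the number of common neighbors over all these tuples gives
\[
\sum_{b\in V}\ \prod_{i=1}^k q_i(b)\ \ge\ \alpha n/2 .
\]
Each product is at most $1$. Hence at least $\alpha n/4$ elements $b$ have product at least $\alpha/4$, and each of them has $q_i(b)\ge\alpha/4$ for all $i$.

We have $\alpha\beta n=\mu^{2k+4-3h}\ge16^k\ge4k$, that is, $\alpha n/4\ge k/\beta$. By Step 1, one of these elements is pure for none of $W_1,\dots,W_k$. Call it $b_S$. In each $W_i$ it has at least $\beta|W_i|$ $E$-neighbors and at least $\beta|W_i|$ $F$-neighbors. Replace $W_i$ by the $E$-neighbors if $i\in S$, and by the $F$-neighbors if $i\notin S$.

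At the end, any choice of $a_i\in W_i$ is shattered by the elements $b_S$. The $a_i$ are distinct, because $b_{\{i\}}$ is near $a_i$ and far from the others. This contradiction proves the lemma. \qed

\section{Undirected Steiner Spanners and Ordinary Spanners}\label{sec:undirected}

We now prove the remaining upper bounds in Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:und}
Let $t>\max\{\lambda(\cM),\sigma(\cM)\}$. For some $\delta>0$, every $n$-point space in $\cM$ has an undirected Steiner $t$-spanner of size $O(n^{2-\delta})$. If $t>1+\kappa(\cM)$, the same holds for ordinary spanners.
\end{theorem}

\subsection{Partition into groups of small diameter}

Fix $\eta>0$ and an integer $k\ge2$. Let $X$ be an $n$-point metric space, let $r>0$, and put $g=\lfloor n^{1/(2k(k+1))}\rfloor$. We assume that $g\ge2$, since for bounded $n$ the complete graph is small enough.

We run stages $i=1,\dots,\lceil2/\eta\rceil$. In stage $i$, as long as some $g$ remaining points have diameter at most $i\eta r$, we remove them as a \emph{group of level $i$}. Let $X_i$ be the union of the groups of level $i$. Points that remain at the end are \emph{leftover}. A $k$-point subset of $X_i$ is \emph{spread} if its separation is at least $(i-1)\eta r$. In this section, a near pair consists of two distinct points at distance at most $r$.

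\begin{lemma}\label{lem:groups}
There are $O(gn)$ near pairs that contain a leftover point. Moreover, fix levels $i,j$, and suppose that there are no spread sets $A\subseteq X_i$ and $B\subseteq X_j$ with all pairs of $A\times B$ near. Then $X_i\times X_j$ contains $O(n^{2-1/(2k)})$ near pairs.
\end{lemma}

\begin{proof}
A ball of radius $r$ has diameter at most $2r$, so it contains fewer than $g$ leftover points. This gives the first claim.

Let $R=g^k$. Every $R$ points of $X_i$ contain a spread set. For $i=1$ this is trivial. For $i>1$, no $g$ points of $X_i$ have diameter at most $(i-1)\eta r$, since they all survived stage $i-1$. Ramsey's theorem, with the bound $\binom{k+g-2}{k-1}\le R$, then gives $k$ points at pairwise distances above $(i-1)\eta r$. By averaging over $R$-point subsets, any $D\ge R$ points of $X_i$ contain at least $\binom Dk/\binom Rk\ge(D/R)^k$ spread sets.

For $b\in X_j$, let $D_b$ be the number of points of $X_i$ that form a near pair with $b$. A spread set $A\subseteq X_i$ has fewer than $R$ common near neighbors in $X_j$, as otherwise these would contain a spread set $B$. Counting pairs $(A,b)$, we get
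\[
\sum_{b:\,D_b\ge R}(D_b/R)^k\ \le\ Rn^k .
\]
By H\"older's inequality,
\[
\sum_bD_b\ \le\ Rn+n^{1-1/k}\big(R^{k+1}n^k\big)^{1/k}\ =\ Rn+g^{k+1}n^{2-1/k}\ =\ O(n^{2-1/(2k)}).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:und}}

In each model, fix $t_0$ strictly between the claimed threshold and $t$. By Lemma~\ref{lem:scales}, it is enough to build an $(r,t_0)$-spanner. Constants may depend on $\eta$ and $k$.

\textbf{Undirected Steiner spanners.}
Choose $\eta$ and $k$ with $\sigma^{(k)}+\eta<t_0$, and form the groups. Suppose $(i+j)\eta>2t_0$. Spread sets $A\subseteq X_i$ and $B\subseteq X_j$ with all cross pairs near would form a $k$-biclique with
\[
\sep(A)+\sep(B)\ \ge\ (i+j-2)\eta r\ >\ 2\sigma^{(k)}r ,
\]
which is impossible. So Lemma~\ref{lem:groups} applies to these pairs of levels. We add a direct edge for each near pair between such levels, and for each near pair with a leftover point. This takes $O(n^{2-1/(2k)})$ edges.

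Every other near pair lies in $G\times G'$ for two groups, possibly equal, whose levels satisfy $(i+j)\eta\le2t_0$. Choose $u\ge i\eta r$ and $v\ge j\eta r$ with $u+v=2t_0r$. Declare the pairs at distance above $t_0r$ to be far. Since $t_0>\lambda(\cM)$, Lemma~\ref{lem:cover} gives a clean cover of the near pairs in $G\times G'$ of weight $O(g^{2-\delta_0})$, where $\delta_0>0$ depends only on $\cM$ and $t_0$.

For each rectangle $A\times B$ of this cover, add a node joined to $A$ by edges of length $u/2$ and to $B$ by edges of length $v/2$. This is the asymmetric star of \cite{AZ23}. It gives paths of length $u$ within $A$, of length $v$ within $B$, and of length $t_0r$ from $A$ to $B$. The first two are not shortcuts because of the group diameters, and the third is not a shortcut because the rectangle is clean. Over all pairs of groups, the stars have $O(n^2g^{-\delta_0})$ edges.

\textbf{Ordinary spanners.}
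Choose $\eta$ and $k$ with $1+\kappa^{(k)}+\eta<t_0$. If $\min\{i,j\}\eta>t_0-1$, then spread subsets of $X_i$ and $X_j$ have separation above $\kappa^{(k)}r$, so Lemma~\ref{lem:groups} applies again. We add direct edges for the near pairs between such levels and for those with a leftover point.

We also add all edges inside each group. Finally, for each group $G$ and each point $y\notin G$ within distance $r$ of $G$, we add one edge of length at most $r$ from $y$ to $G$. These two steps take at most $gn+n^2/g$ edges.

Any near pair without a direct edge has an endpoint $x$ in a group $G$ of diameter at most $(t_0-1)r$. The other endpoint reaches $G$ by one edge and then reaches $x$ by at most one more. The total length is at most $t_0r$. \qed

\section{Spanners for $\ell_p$}\label{sec:lp}

Fix $1\le p<\infty$, and write $\|\cdot\|$ for the $\ell_p$ norm.

\subsection{An additive sketch for the unit ball}

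Let $1/\eta\ge2$ be an integer. Put $\Sigma=\eta\mathbb Z\cap[-1/\eta,1/\eta]$ and $W=\lceil\eta^{-p-1}\rceil$. For $z\in\R$, let $[z]$ be the result of rounding $z$ toward zero to an element of $\Sigma$. Note that $|[z]|\ge1$ exactly when $|z|\ge1$.

For each coordinate $i$, draw $u_i\in(0,1)$ and a color $\chi(i)\in\{1,\dots,W\}$, all uniformly and independently. The \emph{table} of a vector $x$ is $T_x\in\Sigma^W$. Its entry $T_x(c)$ is $[x_iu_i^{-1/p}]$ for the first coordinate $i$ of color $c$ at which this value is nonzero, and is $0$ if there is no such coordinate. Define $w(0,0)=0$, and for all other real $a,b$ define
\[
\phi(a,b)=1-\frac{2^{-p}|a-b|^p}{|a|^p+|b|^p}\in[\tfrac12,1],\qquad
w(a,b)=\big(\mathbf 1_{|a|\ge1}+\mathbf 1_{|b|\ge1}\big)\,\phi(a,b).
\]
Our estimator is $Z(x,y)=\sum_{c=1}^Ww(T_x(c),T_y(c))$, which lies in $[0,2W]$.

\begin{lemma}\label{lem:sketch}
If $\|x\|,\|y\|\le1$, then $\E Z(x,y)$ is within $16p\eta$ of $\|x\|^p+\|y\|^p-2^{-p}\|x-y\|^p$.
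\end{lemma}

\begin{proof}
Let $z_i=x_iu_i^{-1/p}$, $z_i'=y_iu_i^{-1/p}$ and $m_i=\max\{|z_i|,|z_i'|\}$. For $\tau>0$ we have $\Pr[|z_i|\ge\tau]=\min\{1,|x_i|^p\tau^{-p}\}$. So the expected number of coordinates with $m_i\ge\tau$ is at most $2\tau^{-p}$. Since $\phi$ is invariant under scaling,
\[
\E\sum_iw(z_i,z_i')=\|x\|^p+\|y\|^p-2^{-p}\|x-y\|^p .
\]
It remains to bound the effects of rounding and of collisions between colors.

On the region $\max\{|a|,|b|\}\ge1$, the quotient rule bounds both partial derivatives of $\phi$ by $p$ in absolute value. Rounding preserves the two indicators in $w$. If $1\le m_i\le1/\eta$, it moves each argument by at most $\eta$ within this region, so it changes $\phi$ by at most $2p\eta$. The indicators have expected sum at most $2$, so these coordinates contribute expected error at most $4p\eta$. Coordinates with $m_i>1/\eta$ contribute at most $2\cdot2\eta^p\le4\eta$.

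Call $i$ \emph{heavy} if $m_i\ge1$ and \emph{visible} if $m_i\ge\eta$. Compare the contributions of one color to $Z$ and to $\sum_iw([z_i],[z_i'])$. They agree if the color has no heavy coordinate, or at most one visible coordinate. Otherwise they differ by at most twice its number of heavy coordinates. The expected number of heavy coordinates that share a color with another visible one is at most $2\cdot2\eta^{-p}/W\le4\eta$. The total error is at most $4p\eta+4\eta+8\eta\le16p\eta$.
\end{proof}

\subsection{Directed spanners: Proof of Theorem~\ref{thm:lpdir}}\label{sec:lpdir}

Fix an $n$-point set $X\subset\ell_p^d$ and a scale $r$. Pairs at distance at most $r$ are near, and pairs at distance above $(1+\eps)r$ are far. We find a clean cover of weight $O(n^{2-\delta})$. The theorem then follows as in the proof of Theorem~\ref{thm:dir}, after halving $\eps$. Set
\[
\frac1\eta=\Big\lceil\frac{64\cdot4^p}{\eps}\Big\rceil,\qquad
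\zeta=\frac{p\,\eps}{4^{p+1}},\qquad
L=2W|\Sigma|^2+2,\qquad
\gamma=\frac{\zeta}{2\ln L},\qquad
\mu=(5n^{-\gamma})^{1/3}.
\]
Then $16p\eta\le\zeta\le1/16$ and $\gamma=\Omega(\eps4^{-p}/(p+\log(1/\eps)))$. By Lemma~\ref{lem:greedy}, it suffices to find a $\mu$-good rectangle for any set $E$ of at least $\mu n^2$ near pairs. We can then take $\delta=\gamma/4$.

\textbf{Passing to a ball.}
We have $\sum_b\sum_{a:(a,b)\in E}\deg_E(a)=\sum_a\deg_E(a)^2\ge\mu^2n^3$. So for some $b_0$, the set $E'=\{(a,b)\in E:(a,b_0)\in E\}$ has at least $\mu^2n^2$ pairs. All their endpoints are within $2r$ of $b_0$. Translate and scale so that this ball is the unit ball, and let $X'$ be the points of $X$ in it. Near pairs are now at distance at most $1/2$, and far pairs are at distance above $(1+\eps)/2$.

\textbf{A measure on rectangles.}
Draw the tables, and draw $\tau\in(0,1)$ uniformly. For each color $c$ and all $a,b\in\Sigma$, put mass $w(a,b)$ on the rectangle
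\[
\{x\in X':T_x(c)=a\}\times\{y\in X':T_y(c)=b\}.
\]
Put mass $1$ on $\{x\in X':\|x\|^p\le\tau\}\times X'$ and on its transpose. Let $\nu$ be the expectation of this random measure. Its total mass is at most $L$. The mass of the rectangles that contain $(x,y)$ is
\[
K(x,y)=\E Z(x,y)+(1-\|x\|^p)+(1-\|y\|^p),
\]
which is within $\zeta$ of $2-2^{-p}\|x-y\|^p$ by Lemma~\ref{lem:sketch}. Let $K_0=2-4^{-p}-\zeta\in[1,2]$. Near pairs have $K\ge K_0$. Since $(1+\eps)^p\ge1+p\eps$, far pairs have $K\le K_0-2\zeta\le(1-\zeta)K_0$.

\textbf{Amplification.}
Let $k=\lfloor\ln n/(2\ln L)\rfloor$. Let $R=A\times B$ be the intersection of $k$ rectangles in $X'\times X'$, and integrate against the product measure $K_0^{-k}\nu^{\otimes k}$. A pair $(x,y)$ lies in $R$ with mass $(K(x,y)/K_0)^k$, and the total mass is at most $L^k\le\sqrt n$. Hence
\[
\int\big(|F\cap R|+|A|+|B|\big)\ \le\ e^{-\zeta k}n^2+2n^{3/2}\ <\ 5n^{2-\gamma}\ =\ \mu^3n^2\ \le\ \int\mu\,|E'\cap R| .
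\]
So some $R$ has $\mu|E'\cap R|>|F\cap R|+|A|+|B|$. It is nonempty and $\mu$-good for $E$. \qed

\subsection{The thresholds}\label{sec:lpthr}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Theorem~\ref{thm:lpdir} and Lemma~\ref{lem:lbdir} give $\lambda(\ell_p)=1$. By Theorem~\ref{thm:main}, it remains to show that $\kappa(\ell_p)=\sigma(\ell_p)=\kappa_p$. Clearly $\kappa\le\sigma$.

The standard basis vectors are equidistant, so $\kappa\ge1$. Next let $k$ be a power of two, and let $A$ and $B$ be two copies of the rows of a $k\times k$ Hadamard matrix, placed on disjoint sets of coordinates. Distances within a side equal $2(k/2)^{1/p}$, and cross distances equal $(2k)^{1/p}$. So $\kappa\ge2^{1-2/p}$.

For the upper bound, take any $k$-biclique $A,B$, and let $a,a'\in A$ and $b,b'\in B$ be uniform and independent. We use the inequality
\begin{equation}\label{eq:moment}
\E\|a-a'\|^p+\E\|b-b'\|^p\ \le\ 2\kappa_p^p\,\E\|a-b\|^p
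\end{equation}
from \cite{Sch38,NO20}, whose proof we recall in Appendix~\ref{app:moment}. It gives
\[
(1-1/k)\big(\sep(A)^p+\sep(B)^p\big)\ \le\ 2\kappa_p^p\,r(A,B)^p .
\]
By convexity, $\sigma^{(k)}\le\kappa_p(1-1/k)^{-1/p}$, and so $\sigma\le\kappa_p$.
\end{proof}

Andoni and Zhang also consider \emph{metric} Steiner spanners, whose extra nodes are points of $\R^d$ and whose edges have their Euclidean lengths. They prove that stretch $\sqrt2-\eps$ requires $\Omega(n^2\eps^4/\log^2n)$ edges in the worst case \cite{AZ23}. Their constant cannot be improved.

\begin{proposition}\label{prop:sqrt2}
For every $t>\sqrt2$ there is $\delta>0$ such that every $n$-point Euclidean set has a metric Steiner $t$-spanner of size $O(n^{2-\delta})$.
\end{proposition}

\begin{proof}
Choose $\eps\in(0,1)$ with $\sqrt2(1+\eps)<t$, and take the clean cover of Section~\ref{sec:lpdir}. Let $A\times B$ be one of its rectangles. For any independent random points $a\in A$ and $b\in B$, the point $z=(\E a+\E b)/2$ satisfies
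\[
\E\|a-z\|^2+\E\|b-z\|^2=\Var a+\Var b+\tfrac12\|\E a-\E b\|^2\le\E\|a-b\|^2\le(1+\eps)^2r^2 .
\]
The left side depends only on the two marginal distributions. So by the minimax theorem, a single point $z$ in the convex hull of $A\cup B$ has $\|a-z\|^2+\|b-z\|^2\le(1+\eps)^2r^2$ for all $(a,b)\in A\times B$. Then $\|a-z\|+\|z-b\|\le\sqrt2(1+\eps)r$. Join $z$ to $A\cup B$, and apply Lemma~\ref{lem:scales}.
\end{proof}

The Schatten $p$-norm of a matrix is the $\ell_p$ norm of its singular values. It behaves differently from $\ell_p$.

\begin{proposition}\label{prop:schatten}
The family of finite sets of matrices under the Schatten $p$-norm has $\lambda\ge2^{|1/2-1/p|}$.
\end{proposition}

\begin{proof}
Let $\mathsf X_i,\mathsf Z_i$ be the Pauli matrices acting on factor $i$ of $(\R^2)^{\otimes(k+1)}$, for $0\le i\le k$. For $i\in[k]$ and $S\subseteq[k]$, put $a_i=\mathsf Z_i$ and $b_S=\mathsf Z_0\prod_{j\in S}\mathsf X_j$. If $i\in S$, these anticommute, so all singular values of $a_i-b_S$ equal $\sqrt2$. Otherwise they commute and $a_ib_S$ has trace zero, so half of the singular values are $2$ and half are $0$. Up to a common factor, the distances are $2^{1/2}$ and $2^{1-1/p}$. The bound follows, with $S$ replaced by its complement when $p<2$.
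\end{proof}

\subsection{Fast construction: Proof of Theorem~\ref{thm:emd}}\label{sec:emd}

We follow the scheme of \cite{AZ23}: split $P$ into small groups, preprocess each group, and query it with every point of $Q$. To find a ball in which the sketch applies, we use a known near neighbor structure.

\begin{lemma}[\cite{BG19,KP26b}]\label{lem:ann}
For every $p>2$ there is $c=c(p)$ with the following property. Given $r>0$, any $s$ points of $\ell_p^d$ can be preprocessed in time $\poly(ds)$. A query that is within distance $r$ of the set then receives, in time $\poly(d\log s)$ and with probability at least $2/3$, a point of the set within distance $cr$.
\end{lemma}

By the triangle inequality, points common to $P$ and $Q$ can be matched to each other, so assume that the sets are disjoint. Fix a scale $r$. Split $P$ into $\lceil n/s\rceil$ groups of at most $s$ points, where $s\ge2$ is chosen below. Let $\ell$ be a large constant multiple of $\log(n\log(2\Delta)/\eps)$. Put $\rho=1/(c+1)$ and $\xi=\eps\rho^p/6$, and let $1/\eta$ be the least integer with $2^p(16p+2)\eta\le\xi$.

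\textbf{Messages.}
Fix a group $G$ and an \emph{anchor} $x_0\in G$. Translate and scale so that the ball of radius $(c+1)r$ around $x_0$ is the unit ball. The scale $r$ becomes $\rho$. Let $G_0$ be the part of $G$ in this ball.

The \emph{message} of a point $y$ in the ball consists of $\lceil2W^2\eta^{-2}\ln(20s)\rceil$ independent tables of $y$, together with the value $\omega$ of $\|y\|^p$ rounded down to a multiple of $\eta$. There are at most $s^{M}$ possible messages, where $M=\eta^{-O(p)}$. A message determines a vector $v\in\R^{G_0}$ by
\[
v(x)=2^p\big(\|x\|^p+\omega-\bar Z(x,y)\big),
\]
where $\bar Z$ is the average of $Z$ over the tables. By Hoeffding's inequality, $|\bar Z-\E Z|>\eta$ has probability at most $1/(10s)$ for each $x$. So by Lemma~\ref{lem:sketch}, with probability at least $0.9$ the message is \emph{accurate}, meaning that $|v(x)-\|x-y\|^p|\le\xi$ for all $x\in G_0$.

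\textbf{Preprocessing.}
For each group, build $\ell$ independent copies of the structure of Lemma~\ref{lem:ann}. For each anchor, draw the randomness for $\ell$ independent messages. For each of these $\ell$ copies and each possible message, compute $v$ and create a Steiner node with edges of length $0$ to $\{x\in G_0:v(x)\le\rho^p+3\xi\}$. For every two nodes of the same anchor, record whether their vectors \emph{agree}, meaning that they differ by at most $2\xi$ in every entry. This takes time $n\,s^{2M+O(1)}\poly(d\ell)$ in total.

\textbf{Queries.}
For each $y\in Q$ and each group $G$, query the $\ell$ near neighbor structures and check their answers. If none is within $cr$ of $y$, do nothing. Otherwise use such an answer as the anchor, and compute the $\ell$ messages of $y$. Using the records, select a message that agrees with more than half of them, if there is one. Add an edge from $y$ to its node, of length $(1+\eps)r$ in the original units. The queries take time $O(n^2/s)\cdot\poly(d\ell)$.

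\textbf{Correctness.}
By a Chernoff bound and a union bound, the following holds with high probability for all $y$, all $G$ and all $O(\eps^{-1}\log(2\Delta))$ scales used below. An anchor is found whenever $G$ has a point within $r$ of $y$, and whenever an anchor is found, more than half of the messages are accurate.

Accurate messages agree with each other, so a message is selected. It agrees with an accurate one, so its error is at most $3\xi$. Every $x\in G$ within $r$ of $y$ lies in $G_0$ and has $v(x)\le\rho^p+3\xi$, so it is reached from $y$. Conversely, every $x$ that is reached has $\|x-y\|^p\le\rho^p+6\xi=(1+\eps)\rho^p$ after scaling. So no distance is shortened.

\textbf{The matching.}
Take the union of these graphs over the scales $r=d_{\min}(1+\eps)^i$ for $0\le i\le\lceil\log_{1+\eps}\Delta\rceil$, where $d_{\min}$ is the smallest nonzero distance in $P\cup Q$. (Any bounds on the smallest and largest distance that are within a factor $\poly(nd)$ of the truth will do, and projecting onto a random line provides them.) The union approximates all distances from $Q$ to $P$ within a factor $(1+\eps)^2$. Choose $s=\lceil n^{1/(CM)}\rceil$ for a large constant $C$. Then its size and construction time are $n^{2-\Omega(1/M)}\poly(d,\log\Delta)$.

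Round the lengths up to multiples of $\eps d_{\min}$, and send one unit of flow out of each point of $Q$ and into each point of $P$. An integral minimum-cost flow in a graph with $m$ edges and integer data bounded by $D$ can be found with high probability in time $m^{1+o(1)}\poly(\log D)$ \cite{CKLPPS22}. The flow decomposes into two-edge paths, which form a perfect matching of length at most $(1+\eps)^3$ times the optimum. Rescaling $\eps$ proves the theorem, with $\delta=\Omega(1/M)$. \qed

\section{Removing the Dependence on the Number of Scales}\label{sec:scales}

It remains to combine the scales at a cost that does not depend on the aspect ratio. We use nested nets, following \cite{HIS13,AZ23}, and count the active points as in \cite{KP26a}. The lemma holds in every model considered in this paper.

\begin{lemma}\label{lem:scales}
Fix $1\le t_0<t$, $\delta\in(0,1)$ and $C\ge1$. Let $X$ be an $n$-point metric space. Suppose that for every $r>0$, each $m$-point subspace of $X$ has an $(r,t_0)$-spanner with at most $Cm^{2-\delta}$ edges. Then $X$ has a $t$-spanner with $O(Cn^{2-\delta})$ edges, where the constant depends only on $t_0$ and $t$.
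\end{lemma}

\begin{proof}
Choose $\theta\in(0,1/4)$ with $(t_0+4\theta)(1+\theta)/(1-4\theta)\le t$, and let $r_i=(1+\theta)^i$ for $i\in\mathbb Z$. Put $N_i=X$ whenever $r_i$ is below the smallest distance in $X$. For larger $i$, let $N_i$ be a maximal subset of $N_{i-1}$ with pairwise distances above $\theta^2r_i$. Join each point of $N_{i-1}\setminus N_i$ to a closest point of $N_i$, in both directions if the model is directed. This takes $O(n)$ edges. Following them, each $x\in X$ reaches a point $\pi_i(x)\in N_i$ along a path of length at most $\sum_{j\le i}\theta^2r_j\le2\theta r_i$.

Let $V_i$ be the set of points of $N_i$ that have another point of $N_i$ within distance $r_i$. For every $i$, add an $(r_i,t_0)$-spanner of $V_i$.

For $x\ne y$, take the least $i$ with $(1-4\theta)r_i\ge d(x,y)$. Then $d(\pi_i(x),\pi_i(y))\le r_i$, so these two points are equal or both lie in $V_i$. Hence $x$ reaches $y$ along a path of length at most $(t_0+4\theta)r_i\le t\cdot d(x,y)$.

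To count edges, fix an integer $h$ with $\theta^2(1+\theta)^h\ge2$. A graph without isolated vertices has a spanning forest of stars, each with at least one edge. So $V_i$ splits into sets of size at least $2$ and diameter at most $2r_i$. The net $N_{i+h}$ keeps at most one point of each set, which gives $|V_i|\le2(|N_i|-|N_{i+h}|)$. Therefore $\sum_i|V_i|\le2hn$, and $\sum_iC|V_i|^{2-\delta}\le2hCn^{2-\delta}$.
\end{proof}

\appendix

\section{The Moment Inequality}\label{app:moment}

Both sides of \eqref{eq:moment} are sums over coordinates, so we may treat one coordinate $i$ at a time. For $1\le p\le2$ we have $\kappa_p=1$, and the inequality is Schoenberg's theorem that $|u-v|^p$ is a kernel of negative type on $\R$ \cite{Sch38}.

For $p>2$ we interpolate, as in \cite{NO20}. Give each of $A\times B$, $A\times A$ and $B\times B$ the uniform probability measure. For a complex function $f$ on $A\times B$, define $Tf$ on the disjoint union of $A\times A$ and $B\times B$ by
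\[
Tf(a,a')=\E_b\big[f(a,b)-f(a',b)\big],\qquad Tf(b,b')=\E_a\big[f(a,b)-f(a,b')\big].
\]
Clearly $\|Tf\|_\infty\le2\|f\|_\infty$. The functions $\E_bf-\E f$ and $\E_af-\E f$ are the projections of $f$ onto two orthogonal subspaces, so
\[
\|Tf\|_2^2=2\Var\big(\E_bf\big)+2\Var\big(\E_af\big)\le2\|f\|_2^2 .
\]
By the Riesz--Thorin theorem, $\|Tf\|_p\le2^{1-1/p}\|f\|_p$. Taking $f(a,b)=a_i-b_i$ gives
\[
\E|a_i-a_i'|^p+\E|b_i-b_i'|^p\le2^{p-1}\E|a_i-b_i|^p ,
\]
and $2^{p-1}=2\kappa_p^p$.

\end{document}
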